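# The Largest Superradiant Amplification by Extremal and Sub-Extremal Kerr Black Holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the scattering of scalar, electromagnetic and gravitational waves by Kerr black holes of any spin, up to and including extremality. We prove that, for every multipole and every real frequency, the superradiant amplification factor is smaller than $Z_*=\cosh^2(\pi\delta_*)/\sinh^2(2\pi)\approx137.7\%$, where $\delta_*\approx2.051$ is fixed by a single spheroidal eigenvalue. This constant is optimal. The result is equivalent to an explicit lower bound on the radial Wronskian, and so gives a quantitative form of mode stability which is uniform in the black hole spin, the multipole and the frequency. In particular, it holds arbitrarily close to the superradiant-bound frequency of extremal Kerr. We also show that the largest amplification available at multipole $\ell$ is $\exp[-\pi(2-\sqrt3)\ell+o(\ell)]$.

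## I. Introduction

A wave of frequency $\omega>0$ and azimuthal number $m$ leaves a rotating black hole with more energy than it brought in whenever $\omega<\omega_{\rm SR}\equiv m\Omega_H$, where $\Omega_H$ is the angular velocity of the horizon [1–3]. The fractional gain in energy is the amplification factor $Z$.

Numerical work going back to Teukolsky and Press gives maximal gains of about $0.4\%$, $4.4\%$ and $138\%$ for scalar, electromagnetic and gravitational waves [4,5]. Starobinskii and Churilov [2,3] found by matched asymptotics that, in extremal Kerr, $Z$ can oscillate infinitely often as $\omega\to\omega_{\rm SR}$. Casals and Longo Micchi [6] calculated $Z$ directly in extremal Kerr for several modes and reported a largest value of $137.61\%$. They also searched numerically for unstable modes and found none. Calculations of this kind cover finitely many modes or a limiting regime, and they do not show that $Z$ is bounded.

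A bound on $Z$ is a statement about stability, because $Z$ is inversely proportional to the squared modulus of the Wronskian $W$ in the Green function. Mode stability, $W\neq0$, was proved in sub-extremal Kerr in [7–9]. Teixeira da Costa [10] proved it in extremal Kerr, thereby settling the question raised in [6]. She also bounded $1/|W|$ and the reflection coefficient uniformly in the black hole spin. Her constants depend on a compact set of parameters $(\omega,\ell,m)$ which must avoid $\omega=0$ and $\omega_{\rm SR}$, and she noted that a scattering theory would need a bound valid for all of them.

Estimates which are uniform in frequency exist in sub-extremal Kerr, with constants that depend on the black hole spin [11–13]. Mode-dependent bounds for scalar waves were given in [14]. To our knowledge, no uniform bound has been obtained in extremal Kerr, for any field spin. For the status of non-axisymmetric perturbations of that space-time, see [15,16].

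In this paper we find the optimal uniform bound. Let the black hole have mass $M$ and angular momentum $aM$, and let $s$ be the spin weight of the field. Our main result is that, for all $0\le a\le M$, all $|s|=0,1,2$, all $\ell$ and $m$, and all real $\omega\neq0,\omega_{\rm SR}$,

$$
-1\le Z<Z_*\equiv\frac{\cosh^2(\pi\delta_*)}{\sinh^2(2\pi)},\qquad 1.3768<Z_*<1.3775 . \tag{1.1}
$$

The number $\delta_*$ is defined in Eq. (2.10). No smaller constant will do, since $Z_*$ is the upper limit of $Z$ for $|s|=\ell=m=2$ and $a=M$ as $\omega\to\omega_{\rm SR}^-$. Our second result is that, for each of the three fields,

$$
\lim_{\ell\to\infty}\frac1\ell\,\ln\sup_{a,m,\omega}Z=-\pi(2-\sqrt3). \tag{1.2}
$$

This rate follows from the formulas of [2,3] in the particular case $\ell=m$, $a=M$, $\omega\to\omega_{\rm SR}$. We show that no other choice of parameters gives slower decay.

We work with the equation produced by Whiting's transformation [7]. It has been related to a hidden symmetry of the radial equation in [17–19] and to the Fourier transform in [20]. We express $Z$ exactly through one connection coefficient of that equation. We then continue a solution around its singular points, in the spirit of the monodromy methods of [21]. This reduces an upper bound on $Z$ to an upper bound on a real solution over a finite interval, with no loss in the limit where $Z_*$ is approached. The proofs use no computer calculation.

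The paper is organized as follows. Sec. II defines the scattering problem. Sec. III derives the exact relations and the asymptotics near $\omega_{\rm SR}$ in extremal Kerr. We prove Eq. (1.1) in Sec. IV and Eq. (1.2) in Sec. V, and conclude in Sec. VI. The appendixes treat a Frobenius expansion, the angular eigenvalue and some elementary inequalities. We use geometrized units.

## II. Linear perturbations

### A. Radial equation and amplification factor

We write $x\equiv r-M$, $x_+\equiv\sqrt{M^2-a^2}$ and $\Delta\equiv x^2-x_+^2$. The event horizon is at $r_+=M+x_+$, and $\Omega_H=a/(2Mr_+)$. The factor $Z$ is unchanged under $s\to-s$ and under $(m,\omega)\to(-m,-\omega)$ [4,6]. We therefore take $\omega>0$ and $s=-n$, with $n=0,1,2$.

For a mode proportional to $e^{-i\omega t+im\varphi}$, the radial Teukolsky equation [22] is

$$
\Delta^{n}\frac{d}{dr}\Big(\Delta^{1-n}\frac{dR}{dr}\Big)+\Big[\frac{K^2+2inxK}{\Delta}-4in\omega r-L+n(n-1)\Big]R=0 . \tag{2.1}
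$$

Here $K\equiv(r^2+a^2)\omega-am$ and $L\equiv\lambda+s(s+1)$, where $\lambda$ is the usual separation constant. With $\Theta\equiv\int K\,dr/\Delta$, the ingoing solution is defined by

$$
R^{\rm in}\sim\begin{cases}\Delta^ne^{-i\Theta},& r\to r_+,\\ B^{\rm inc}\,r^{-1}e^{-i\Theta}+B^{\rm ref}\,r^{2n-1}e^{i\Theta},& r\to\infty.\end{cases} \tag{2.2}
$$

Its Wronskian with the upgoing solution is $W=2i\omega B^{\rm inc}$. We use the dimensionless parameters

$$
c\equiv a\omega,\quad \epsilon\equiv2M\omega,\quad\sigma\equiv2x_+\omega,\quad p\equiv4cm-2\epsilon^2,\quad b\equiv4c(m-c). \tag{2.3}
$$

They satisfy $4c^2=\epsilon^2-\sigma^2$ and $b=\epsilon^2+p+\sigma^2$.

We take two standard results from the literature: the balance of incident, extracted and reflected energy, and the resulting expression for $Z$ (see [4], and [6,10] for $a=M$). They read

$$
\omega^{2n+1}|B^{\rm inc}|^2+H=\frac{\mathcal C\,|B^{\rm ref}|^2}{16^n\,\omega^{2n-1}},\qquad Z=\frac{H}{\omega^{2n+1}|B^{\rm inc}|^2}, \tag{2.4}
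$$

where

$$
H\equiv-K_+\prod_{j=1}^n(K_+^2+j^2x_+^2),\qquad K_+\equiv K(r_+)=2Mr_+(\omega-\omega_{\rm SR}). \tag{2.5}
$$

The Teukolsky–Starobinsky constant $\mathcal C\ge0$ equals $1$ for $n=0$ and $L^2+b$ for $n=1$. For $n=2$ it is

$$
\mathcal C=L^2(L-2)^2+2b(L-2)(5L-4)+96c^2(L-2)+9b^2+36\epsilon^2 . \tag{2.6}
$$

If $\omega>\omega_{\rm SR}$, then $H<0$ and Eq. (2.4) gives $-1\le Z<0$. From now on we assume $0<\omega<\omega_{\rm SR}$. Since $4\omega K_+=2\epsilon\sigma-p$, this means $p>2\epsilon\sigma$. It follows that

$$
0<c<\frac m2,\qquad 4c^2\le\epsilon^2<\frac{m^2c}{m-c}<m^2 . \tag{2.7}
$$

### B. Angular eigenvalue

Let

$$
\mu\equiv L+\tfrac14,\qquad N\equiv n^2-\tfrac14,\qquad\tau\equiv1-\frac{2c}{m}\in(0,1).
$$

In Appendix B we show that, for every $\ell$,

$$
\begin{array}{llll}
n=0:&L\ge m;\\
n=1:&L\ge2-3c\ \ (m=1),&L\ge\frac43\ \ (m\ge2);\\
n=2:&L\ge\frac{13}3\ \ (m=1),&L\ge6-\frac{20}3c\ \ (m=2),&L\ge m(m+1)\tau\ \ (m\ge3).
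\end{array} \tag{2.8}
$$

Two consequences will be used below. First, $\mu\ge N$ unless $n=2$ and $m\ge2$. Second, $L<N$ is possible only if $c>1/3$.

Let $L_*$ be the value of $L$ for $n=\ell=m=2$ and $c=1$. We also show in Appendix B that

$$
-0.4564<L_*<-0.4562,\qquad L\ge L_*+5.7\,\tau\quad\text{for }n=m=2,\ \tau\le\tfrac12 . \tag{2.9}
$$

The constant in Eq. (1.1) is

$$
\delta_*\equiv\sqrt{15/4-L_*},\qquad 2.05090<\delta_*<2.05096 . \tag{2.10}
$$

## III. Method and asymptotics

### A. The transformed equation

Our main tool is the equation

$$
(\zeta\xi\,\psi')'+\Big[\frac{\zeta S}{\xi}-L-\frac{n^2}{\zeta}\Big]\psi=0,\qquad\xi\equiv1+\zeta,\qquad S\equiv\epsilon^2+p\,\xi+\sigma^2\xi^2, \tag{3.1}
$$

where a prime denotes $d/d\zeta$. Its coefficients are real for every spin. In terms of $\Phi\equiv|\zeta\xi|^{1/2}\psi$, or of $u\equiv|\zeta|^{1/2}\psi$ and $y\equiv\ln|\xi|$, it becomes

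$$
\Phi''+\frac{S+\frac14-U}{\xi^2}\,\Phi=0,\qquad u_{yy}+(S-U)\,u=0,\qquad U\equiv\frac{\mu\,\xi}{\zeta}+\frac{N\xi}{\zeta^2}. \tag{3.2}
$$

We reserve the symbol $\psi$ for the solution $\zeta^n(1+O(\zeta))$, which is analytic at $\zeta=0$. Near $\xi=0$ we use the solutions $e_\pm=\epsilon^{-1/2}\xi^{\mp i\epsilon}(1+O(\xi))$. There is also a solution $f$ such that [23]

$$
f\sim\begin{cases}\sigma^{-1/2}\,\zeta^{-1+ip/(2\sigma)}\,e^{i\sigma\zeta},&a<M,\\ p^{-1/4}\,\zeta^{-3/4}\,e^{2i\sqrt{p\zeta}},&a=M,\end{cases}\qquad|\zeta|\to\infty,\quad-\tfrac\pi2\le\arg\zeta\le\pi . \tag{3.3}
$$

For any two solutions, $[f_1,f_2]\equiv\zeta\xi(f_1f_2'-f_1'f_2)$ is constant. On $\zeta>0$ we have $\psi=Af+\bar A\bar f$ with $A\ne0$, and on the negative imaginary axis $\psi\sim Af$. We define

$$
I\equiv|[\psi,f]|^2=4|A|^2,\qquad\gamma\equiv\frac{\mathcal C}{((2n)!)^2},\qquad\mathcal A\equiv\pi\gamma I,\qquad\mathcal B\equiv\pi\gamma\,|[\psi,e_+]|^2 . \tag{3.4}
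$$

For $a<M$ we also set $\beta\equiv p/(2\sigma)-\epsilon=-K_+/x_+>0$ and $\theta\equiv e^{-2\pi\beta}$. For $a=M$ we set $\theta\equiv0$.

### B. An exact formula for the amplification factor

We now show that

$$
1+\frac1Z=\frac{\mathcal A}{1-\theta}. \tag{3.5}
$$

Here $1/Z$ stands for $\omega^{2n+1}|B^{\rm inc}|^2/H$, so we do not assume that $B^{\rm inc}\neq0$.

Put $R=\Delta^ne^{-i\Theta}F$ and $X\equiv2i\omega x$. Eq. (2.1) becomes

$$
(X^2+\sigma^2)F_{XX}-\big[X^2-2(n+1-i\epsilon)X+p+\sigma^2\big]F_X-\big[(2n+1)(X+i\epsilon)+L-n(n+1)\big]F=0 .
$$

For ${\rm Re}\,x>x_+$, one solution is

$$
F=\int_0^{-i\infty}e^{-X\zeta}g(\zeta)\,d\zeta,\qquad g\equiv\zeta^n\xi^{-i\epsilon}\psi . \tag{3.6}
$$

Indeed, integration by parts leaves the boundary term $-2n\,g(0)=0$ and the condition

$$
\zeta\xi g''+\big[1-2n+2(1-n+i\epsilon)\zeta\big]g'+\big[\sigma^2\zeta\xi+p\zeta-L+n(n-1)-(2n-1)i\epsilon\big]g=0, \tag{3.7}
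$$

which is equivalent to Eq. (3.1).

Let $F^{\rm in}$ correspond to $R^{\rm in}$. We evaluate the constant

$$
\mathcal W\equiv\Delta^{n+1}e^{-2i\Theta}\big(F^{\rm in}\partial_rF-F\,\partial_rF^{\rm in}\big)
$$

at both ends. At infinity, Watson's lemma gives $F\sim(2n)!\,X^{-2n-1}$, so that

$$
|\mathcal W|=(2n)!\,(2\omega)^{-2n}\,|B^{\rm ref}| . \tag{3.8}
$$

At the horizon $F^{\rm in}\to1$ with bounded derivative. The singular behaviour of $F$ comes from large $\zeta$ in Eq. (3.6), and only the term with $\partial_rF$ contributes to $\mathcal W$.

For $a<M$ we have $\zeta g\sim A\sigma^{-1/2}\zeta^{n+i\beta}e^{i\sigma\zeta}$. Hence, as $x\to x_+$,

$$
F_X\sim-A\,\sigma^{-1/2}\,\Gamma(n+1+i\beta)\,(X-i\sigma)^{-n-1-i\beta},\qquad\arg(X-i\sigma)=\tfrac\pi2 .
$$

Since $|\Gamma(n+1+i\beta)|^2e^{\pi\beta}=2\pi H\,x_+^{-2n-1}/(1-\theta)$, we obtain

$$
|\mathcal W|^2=\frac{\pi IH}{\omega^{2n+1}(1-\theta)} . \tag{3.9}
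$$

For $a=M$ we let $x\to0$ along $\arg x=\pi/4$, where $F^{\rm in}$ is recessive and keeps its asymptotic form. The exponent in the integrand is

$$
-X\zeta+2i\sqrt{p\zeta}=-X\big(\sqrt\zeta-\sqrt{\zeta_0}\big)^2-p/X,\qquad\zeta_0\equiv-p/X^2 .
$$

The point $\zeta_0$ lies on the contour, and Laplace's method gives

$$
F_X\sim-2A\,p^{-1/4}\sqrt{\pi/X}\;\zeta_0^{\,n+3/4-i\epsilon}\,e^{-p/X}.
$$

Now $|e^{-2i\Theta}|\sim|x^{-2i\epsilon}e^{p/X}|$, $|x^{-2i\epsilon}\zeta_0^{-i\epsilon}|=1$ and $H=(p/4\omega)^{2n+1}$. This yields Eq. (3.9) again, with $\theta=0$.

Eqs. (2.4), (3.8) and (3.9) together give Eq. (3.5).

### C. Continuation around the singular points

We continue $f$ through the upper half-plane to the whole real axis. The flux $J\equiv\zeta\xi\,{\rm Im}(\bar ff')$ is constant on each of the intervals $\zeta>0$, $-1<\zeta<0$ and $\zeta<-1$. With $q\equiv e^{-2\pi\epsilon}$, Eq. (3.3) gives $J=1$ on the first interval and $J=q\theta$ on the third.

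In Appendix A we show that $\gamma>0$ and that there is a solution $\chi$ with $[\psi,\chi]=1$ such that $\chi-\gamma\psi\ln\zeta$ is a Laurent series with real coefficients. Write $f=\alpha_1\psi+\alpha_2\chi$, so that $J={\rm Im}(\bar\alpha_1\alpha_2)$ and $|\alpha_2|^2=I$. Passing above $\zeta=0$ replaces $\ln\zeta$ by $\ln|\zeta|+i\pi$, which adds $i\pi\gamma\alpha_2$ to $\alpha_1$. Thus $J=1-\mathcal A$ on the middle interval.

Next write $f=c_+e_++c_-e_-$. The fluxes on the two sides of $\xi=0$ give

$$
|c_+|^2-|c_-|^2=1-\mathcal A,\qquad q^{-1}|c_+|^2-q\,|c_-|^2=q\theta . \tag{3.10}
$$

Since $\psi$ is real on the middle interval, $[\psi,e_-]$ is the complex conjugate of $[\psi,e_+]$. Therefore

$$
\frac{\mathcal A}{\mathcal B}\le(|c_+|+|c_-|)^2\le(1+q)\big(q^{-1}|c_+|^2+|c_-|^2\big)=\frac{1+q}{1-q}\,(\mathcal A-1+q\theta).
$$

The left-hand side is positive, so $\mathcal A>1-\theta$ and $B^{\rm inc}\ne0$. By Eq. (3.5), $1+Z=\mathcal A/(\mathcal A-1+\theta)$. We conclude that

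$$
1+Z\le\mathcal B\,\coth(\pi\epsilon). \tag{3.11}
$$

### D. The superradiant bound in extremal Kerr

We use the subscript $0$ for the reference problem obtained by setting $p=\sigma=0$ in Eq. (3.1) at fixed $\epsilon$ and $L$. Its regular solution is

$$
\psi_0=\zeta^n\xi^{i\epsilon}\,{}_2F_1\big(n+\tfrac12+i\epsilon+i\delta,\ n+\tfrac12+i\epsilon-i\delta;\ 2n+1;\ -\zeta\big),\qquad\delta^2\equiv\epsilon^2-\mu .
$$

Setting $b=4c^2=\epsilon^2$ in $\mathcal C$ gives

$$
\mathcal C_0=\prod_{j=0}^{n-1}\Big[\big(L-j(j+1)\big)^2+(2j+1)^2\epsilon^2\Big]. \tag{3.12}
$$

By Gauss's connection formula, the coefficient of $\xi^{i\epsilon}$ in $\psi_0$ has modulus $(2n)!\,|\Gamma(2i\epsilon)|/|\Gamma_+\Gamma_-|$, where $\Gamma_\pm\equiv\Gamma(n+\frac12+i\epsilon\pm i\delta)$. The reflection formula gives

$$
|\Gamma_+\Gamma_-|^2=\frac{\pi^2\,\mathcal C_0}{\sinh^2(\pi\epsilon)+\cosh^2(\pi\delta)}
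$$

for both real and imaginary $\delta$. Hence

$$
\mathcal B_0\coth(\pi\epsilon)=1+Z_0,\qquad Z_0\equiv\frac{\cosh^2(\pi\delta)}{\sinh^2(\pi\epsilon)} . \tag{3.13}
$$

Now take $a=M$. Eq. (3.10) gives $|c_+|=q|c_-|$ and $\mathcal A-1=(1-q^2)|c_-|^2$, so that

$$
1+Z=\mathcal B\,\frac{\cosh(2\pi\epsilon)+\cos\phi}{\sinh(2\pi\epsilon)},\qquad\phi\equiv\arg\frac{c_+[\psi,e_+]}{c_-[\psi,e_-]} . \tag{3.14}
$$

As $\omega\to\omega_{\rm SR}^-$ we have $p\to0$ and $\epsilon\to m$. The solutions $\psi$ and $e_\pm$ depend continuously on the parameters, so $\mathcal B\to\mathcal B_0$.

Suppose that $\delta^2$ has a positive limit $\delta_{\rm SR}^2$. On $\xi<0$, the function $f$ is a multiple of the real solution which decays at $-\infty$. There $S-U\ge\delta^2/2$ on an interval of $y$ whose length diverges as $p\to0$. By Sturm's theorem, the number of zeros of $f$ in $\xi<-1$ diverges. Its Prüfer angle at $\xi=-1$, counted from $-\infty$, is therefore an unbounded continuous function of $\omega$.

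That angle, modulo $\pi$, determines $\arg(c_+/c_-)$ through a homeomorphism of circles which extends continuously to $p=0$. Hence $\phi$ is unbounded too, and $\cos\phi$ takes each of the values $\pm1$ infinitely often. We obtain

$$
\limsup_{\omega\to\omega_{\rm SR}^-}Z=\frac{\cosh^2(\pi\delta_{\rm SR})}{\sinh^2(\pi m)},\qquad\liminf_{\omega\to\omega_{\rm SR}^-}Z=\frac{\sinh^2(\pi\delta_{\rm SR})}{\cosh^2(\pi m)} . \tag{3.15}
$$

This proves the range of oscillation predicted in [2,3]. For $n=\ell=m=2$, the upper limit is $Z_*$.

## IV. Superradiance

In this section we prove Eq. (1.1). When $\mu\ge N$ we bound $\mathcal A$ from below and use Eq. (3.5), which gives $Z\le1/(\mathcal A-1)$ if $\mathcal A>1$. When $\mu<N$ we bound $\mathcal B$ from above and use Eq. (3.11).

Both steps rest on a classical identity, related to the third-order equation for products of solutions (see, e.g., [24]). If $v$ is a real solution of $v''+Qv=0$ and $h$ is any smooth function, then

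$$
E\equiv h\,v'^2-h'vv'+\big(\tfrac12h''+Qh\big)v^2\quad\text{satisfies}\quad E'=\tfrac12\big(h'''+4Qh'+2Q'h\big)v^2 . \tag{4.1}
$$

### A. Non-zero spin with $\mu\ge N$

Let $\varkappa\equiv\max(0,N-L)\le1/4$. If $\varkappa>0$ then $\epsilon\ge2c>2/3$, so $\varkappa\le2\epsilon^2$ in all cases. We apply Eq. (4.1) to $v=\Phi$ on $\zeta>0$, with

$$
h\equiv\frac{\xi}{\sqrt{S+\varkappa}} .
$$

This function is increasing for $\xi>0$. With $\alpha\equiv\epsilon^2+\varkappa$, its higher derivatives are given by

$$
\begin{aligned}
-(S+\varkappa)^{5/2}\,h''&=\alpha p+\big(3\alpha\sigma^2+\tfrac14p^2\big)\xi+p\sigma^2\xi^2,\\
(S+\varkappa)^{7/2}\,h'''&=\tfrac34\alpha(3p^2-4\alpha\sigma^2)+\big(\tfrac{15}2\alpha p\sigma^2+\tfrac38p^3\big)\xi+\big(12\alpha\sigma^4+\tfrac32p^2\sigma^2\big)\xi^2+3p\sigma^4\xi^3 .
\end{aligned}
$$

The superradiance condition $p>2\epsilon\sigma$ implies $3p^2\ge4\alpha\sigma^2$. Thus $h''\le0$ and $h'''\ge0$ for all $\xi\ge0$.

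In Eq. (3.2) we have $Q=h^{-2}-V$, with

$$
V=\frac N{\zeta^2}+\frac1{\xi^2}\Big(L-N+\varkappa+\frac{\mu-N}{\zeta}\Big).
$$

Eq. (4.1) then gives

$$
E'\ge-\frac{(Vh^2)'}{h}\,\Phi^2,\qquad E(\infty)=I, \tag{4.2}
$$

where the limit follows from Eq. (3.3).

For $n=1,2$ we have $E=O(\zeta^{2n-1})$ at the origin. The second term of $V$, multiplied by $h^2$, is non-increasing. Concavity gives $h-\zeta h'\ge h|_{\zeta=0}=1/k$, where $k^2\equiv b+\varkappa$. Therefore

$$
I\ge\frac{2N}{k}\int_0^\infty\frac{\Phi^2}{\zeta^3}\,d\zeta . \tag{4.3}
$$

Since $Q\le k^2-N/\zeta^2$, Sturm's comparison theorem gives

$$
\Phi\ge n!\,(2/k)^n\sqrt\zeta\,J_n(k\zeta)\qquad\text{for }0\le k\zeta\le j_n,
$$

where $j_n$ is the first positive zero of the Bessel function $J_n$. We insert this in Eq. (4.3). The resulting integral is evaluated by Eq. (4.1) for the Bessel equation, with constant $h=1/k$. We obtain

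$$
\mathcal A\ge\pi j_nJ_n'(j_n)^2\;\frac{\mathcal C}{((2n-1)!!)^2\,(b+\varkappa)^n}. \tag{4.4}
$$

The last fraction is at least $1$. For $n=1$ this is because $L\ge1/2$. For $n=2$ we have $L\ge7/2$, and Eq. (2.6) gives $\mathcal C\ge27+40b+9b^2$.

The tabulated values [25] are $j_1=3.83171$, $|J_1'(j_1)|=0.40276$, $j_2=5.13562$ and $|J_2'(j_2)|=0.33967$. They give $\mathcal A>1.95$ for $n=1$ and $\mathcal A>1.86$ for $n=2$. Hence

$$
Z<1.06\quad(n=1),\qquad Z<1.17\quad(n=2,\ L\ge\tfrac72). \tag{4.5}
$$

### B. Scalar field

For $n=0$ we use the same $h$, with $\varkappa=0$. The function $\xi^2V=L+L/\zeta-1/(4\zeta^2)$ is positive and non-increasing for $\zeta\ge\zeta_1\equiv1/(2L)$. Eq. (4.2) therefore gives $I\ge E(\zeta_1)$.

By Eq. (2.8), $L\ge1$ and $b\le m^2\le L^2$. Also $S\le b\,\xi^2$ for $\zeta\ge0$. It follows that $L-\zeta S/\xi>0$ on $[0,\zeta_1]$, so that $\psi\ge1$ and $\psi'\ge0$ there. Integrating Eq. (3.1), we find

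$$
\zeta\xi\psi'\big|_{\zeta_1}\ge\int_0^{\zeta_1}(L-L^2\zeta\xi)\,d\zeta\ge\frac12-\frac18-\frac1{24}=\frac13 .
$$

The function $h$ vanishes at $\xi=0$. Taylor's theorem and the signs of $h''$ and $h'''$ then give $h-\xi h'\ge0$ and $\frac12\xi^2h''\ge-(h-\xi h')$. Let $\Lambda\equiv\Phi'/\Phi$, which satisfies $\Lambda\ge1/\xi$ on $(0,\zeta_1]$. On that interval,

$$
\frac E{\Phi^2}\ge\frac1h+h\Big(\Lambda^2-\frac\Lambda\xi-V\Big)\ge\frac1h+h\Big(\frac{\psi'}{\zeta\psi}+\frac{\frac12-L\zeta}{\zeta^2\xi}\Big).
$$

The last term vanishes at $\zeta_1$. The inequality of arithmetic and geometric means now gives $E(\zeta_1)\ge2\sqrt{\zeta\xi\psi'}\ge2/\sqrt3$. Thus $\mathcal A\ge2\pi/\sqrt3$, and

$$
Z<0.39\qquad(n=0). \tag{4.6}
$$

### C. Gravitational field with $\mu<N$

Only the modes with $n=2$, $m\ge2$ and $L<7/2$ remain. We shall show that they satisfy

$$
1+Z\le\frac{\mathcal C}{\mathcal C_0}\,\frac{1+Z_0}{1+\eta},\qquad\eta\equiv\begin{cases}p/12,&m=2,\\0,&m\ge3.\end{cases} \tag{4.7}
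$$

We work on $0<\xi<1$ with the variable $y$. There $U=\sum_{j\ge1}U_j\xi^j$, with $U_j=Nj-\mu>0$. From the solution $e_+$ of the reference problem we form

$$
\rho\equiv\epsilon\,(1-\xi)\,|e_{+,0}|^2=\sum_{j\ge0}\rho_j\xi^j,\qquad\rho_0=1 .
$$

This function obeys $\rho_{yyy}+4(\epsilon^2-U)\rho_y-2U_y\rho=0$, that is,

$$
j\,(j^2+4\epsilon^2)\,\rho_j=\sum_{i=1}^j(4j-2i)\,U_i\,\rho_{j-i}. \tag{4.8}
$$

All the $\rho_j$ are therefore positive. We claim that

$$
p\,\xi\,(2\rho_y+\rho)\ge\eta\,U_y . \tag{4.9}
$$

This is clear if $\eta=0$. For $m=2$ we have $\epsilon<2$ and $\mu>-1/4$, and we first show by induction that $\rho_j\ge U_j/15$ for $j\ge1$. Eq. (4.8) and the induction hypothesis give

$$
(j^2+16)\,\rho_j\ge2U_j+\tfrac15\sum_{i=1}^{j-1}U_iU_{j-i}.
$$

It thus suffices that $3\sum_iU_iU_{j-i}\ge(j^2-14)\,U_j$, which is trivial for $j\le3$. For $j\ge4$ we use $U_i\ge U_j(i-1)/(j-1)$ and $U_{j-i}\ge N(j-i-1)$. These give

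$$
3\sum_iU_iU_{j-i}\ge\tfrac{15}8(j-2)(j-3)\,U_j ,
$$

which is enough because $7j^2-75j+202$ has negative discriminant.

It follows that $2\rho_y+\rho\ge1+\frac2{15}U_y$. Moreover $0<U_y/\xi\le(4+\frac72\xi)/(1-\xi)^3$. Eq. (4.9) is then a consequence of

$$
(1-\xi)^3\ge\tfrac12-\tfrac34\xi\ge\big(\tfrac1{12}-\tfrac2{15}\xi\big)\big(4+\tfrac72\xi\big).
$$

The first inequality is the tangent-line bound at $\xi=1/2$. The second is $28\xi^2-30.5\xi+10\ge0$, whose discriminant is negative.

We now apply Eq. (4.1) to $v=u$, with $Q=S-U$ and $h=(\rho+\eta)/(1+\eta)$. By Eq. (4.9),

$$
(1+\eta)\,E_y\ge\big[p\,\xi\,(2\rho_y+\rho)-\eta\,U_y\big]u^2\ge0 .
$$

As $y\to-\infty$, $E$ tends to $\epsilon\,|[\psi,e_+]|^2$. As $y\to0$, its limit is fixed by the leading terms $u\sim|y|^{5/2}$, $\rho\propto|y|^{-3}$ and $Q\sim-N/y^2$, none of which involves $p$ or $\sigma$. In the reference problem with $h=\rho$, the function $E$ is constant. Comparing the two problems, we find

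$$
(1+\eta)\,|[\psi,e_+]|^2\le|[\psi_0,e_{+,0}]|^2 .
$$

Together with Eqs. (3.11) and (3.13), this proves Eq. (4.7).

### D. The largest amplification

The right-hand side of Eq. (4.7) is an elementary function. In Appendix C we bound it in three cases, which by Eq. (2.8) exhaust the range $L<7/2$.

(i) For $m=2$ and $\tau\le1/4$,

$$
\frac{\mathcal C}{\mathcal C_0(1+\eta)}\le1+\tfrac{14}3\tau,\qquad Z_0\le Z_*\,\frac{1-3.4\,\tau}{1+\frac{14}3\tau}. \tag{4.10}
$$

Hence $Z\le Z_*-(3.4Z_*-\frac{14}3)\tau<Z_*$.

(ii) For $m=2$ and $1/4<\tau<5/8$, we have $\mathcal C/\mathcal C_0\le2.4$, $Z_0<0.06$ and $p>1.15$. Hence $Z<1.33$.

(iii) For $m\ge3$, we have $(1+Z_0)\,\mathcal C/\mathcal C_0<2.34$. Hence $Z<1.34$.

Together with Eqs. (4.5) and (4.6), this proves Eq. (1.1). Eq. (3.15) shows that the constant is optimal.

By Eq. (2.4), the bound $|Z|<Z_*$ can be written as

$$
|W|^2>\frac4{Z_*}\,|\omega|^{1-2n}\,|K_+|\prod_{j=1}^n\big(K_+^2+j^2(M^2-a^2)\big). \tag{4.11}
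$$

This holds for all $0\le a\le M$, all $\ell$ and $m$, and all real $\omega\ne0,\omega_{\rm SR}$. In extremal Kerr it shows that $|W|$ cannot vanish faster than $|\omega-\omega_{\rm SR}|^{n+1/2}$ along the real axis at the superradiant branch point, with a constant independent of $\ell$.

## V. Large multipoles

We now prove Eq. (1.2). For the lower bound we take $\ell=m$ and $a=M$. By Eqs. (B3) and (B4), $L=\ell^2/4+O(\ell)$ at $\omega_{\rm SR}$, so that $\delta_{\rm SR}=\sqrt3\,\ell/2+O(1)$. Eq. (3.15) then gives $\sup Z\ge\exp[-\pi(2-\sqrt3)\ell-O(1)]$.

For the upper bound, consider any superradiant mode and write $c=\ell(1-\hat\tau)/2$, with $0<\hat\tau<1$. We have

$$
S=b+(b-4c^2)\zeta+\sigma^2\zeta^2,\qquad b\le\ell^2,\qquad2\sigma^2\le b-4c^2\le2\ell^2\hat\tau .
$$

Let $w\equiv\zeta/\xi$. For $0<w\le1/4$, that is, $\zeta\le1/3$, it follows that $S\le\ell^2(1+\hat\tau)$. Eq. (B3) gives $L\ge\ell^2(1+2\hat\tau)/4-4\ell$.

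Fix $w_0<1/4$. For all large $\ell$, uniformly in $a$, $m$ and $\omega$, we then have $L/w-S\ge\ell^2(w_0/w-1)$ on $0<w\le w_0$. There Eq. (3.1) gives

$$
\frac{d^2\psi}{d(\ln w)^2}=\big[\zeta^2(L/w-S)+n^2\xi\big]\psi\ge\big[\ell^2\zeta^2(w_0/w-1)+n^2\big]\psi .
$$

In particular, $\psi$ is non-decreasing and $\psi\ge w^n$. Across an interval of length $d$ in $\ln w$ on which the bracket exceeds $\ell^2\kappa^2$, the solution grows by a factor of at least $\cosh(\ell\kappa d)$. Taking lower Riemann sums, we obtain for each fixed $w\le w_0$

$$
\ln\psi\ge\ell\int_0^w\sqrt{\frac{w_0}{w'}-1}\;\frac{dw'}{1-w'}-o(\ell). \tag{5.1}
$$

At $w=w_0$ the integral equals $\pi(1-\sqrt{1-w_0})$.

For large $\ell$, Secs. IV A and IV B apply with $\varkappa=0$. They show that $E$ is non-negative and non-decreasing for $\zeta\ge1/(2L)$. Eq. (4.2) also gives $E'\ge-U'\zeta\psi^2/\sqrt S$. On any fixed interval $w_1\le w\le w_0$ with $w_1>0$, this exceeds $\psi^2$ for large $\ell$.

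We integrate over that interval and use Eq. (5.1) and $\mathcal C\ge1$. Letting $\ell\to\infty$ and then $w_1,w_0\to1/4$, we find $\ln\mathcal A\ge\pi(2-\sqrt3)\ell-o(\ell)$, uniformly in $a$, $m$ and $\omega$. Since $Z\le1/(\mathcal A-1)$, Eq. (1.2) follows.

## VI. Conclusions

We have shown that the numerically observed gain of about $138\%$ is an upper limit for all scalar, electromagnetic and gravitational modes of all Kerr black holes, and we have identified its exact value. The figure of $137.61\%$ in [6] lies just below $Z_*$, as it must. The energy fluxes at infinity are sums over modes, so any superposition of ingoing modes returns at most $1+Z_*<2.38$ times its incident energy. Eq. (4.11) gives a Wronskian bound without the restriction to compact sets of frequencies and multipoles in [10].

Two questions remain open here. Our separate bounds for the scalar and electromagnetic fields are far above the numerical maxima of $0.4\%$ and $4.4\%$, which we have not proved. Also, our estimates concern scattering amplitudes at real frequency. They do not by themselves give boundedness or decay for the initial value problem on extremal Kerr, where trapping and the horizon instabilities [15] must be controlled as well.

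## Appendix A: The logarithmic solution

For $n=0$, the solution $\chi$ of Sec. III C is $\psi\int d\zeta/(\zeta\xi\psi^2)$, and $\gamma=1$.

For $n=1,2$ we substitute $g=e^{i\sigma\zeta}\sum_{j\ge0}a_j\zeta^j$, with $a_0=1$, in Eq. (3.7). Writing $\varsigma\equiv\epsilon+\sigma$, we find

$$
(j+1)(2n-1-j)\,a_{j+1}=P_ja_j+T_ja_{j-1},
$$

where

$$
P_j\equiv(j-n)(j-n+1)-L+i\varsigma(2j+1-2n),\qquad T_j\equiv b-\varsigma^2+2i\sigma(j-n).
$$

Define $D_0=1$, $D_1=P_0$ and $D_{j+1}=P_jD_j+j(2n-j)T_jD_{j-1}$. At $j=2n-1$ the left-hand side of the recurrence vanishes, while the right-hand side equals $D_{2n}/((2n-1)!)^2$.

A term $\zeta^{2n}\ln\zeta$ in $g$ contributes $2n\,\zeta^{2n-1}$ to Eq. (3.7). The solution of Eq. (3.1) which starts as $\zeta^{-n}$ therefore contains the term

$$
-\frac{D_{2n}}{2n\,((2n-1)!)^2}\,\psi\ln\zeta .
$$

The bracket of $\psi$ with this solution is $-2n$. Dividing by $-2n$ and taking the real part gives $\chi$, provided that $D_{2n}=\mathcal C$.

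For $n=1$, $D_2=|P_0|^2+T_1=L^2+b$. For $n=2$, with $\lambda=L-2$,

$$
\begin{aligned}
D_4&=|P_0P_1+3T_1|^2+4T_2|P_0|^2\\
&=(\lambda L+3b-6\varsigma^2)^2+(4\lambda\varsigma+6\epsilon)^2+4(b-\varsigma^2)(\lambda^2+9\varsigma^2)\\
&=(\lambda L+3b)^2+4b\lambda^2+24\lambda(\epsilon^2-\sigma^2)+36\epsilon^2 .
\end{aligned}
$$

This agrees with Eq. (2.6). In both cases $\mathcal C>0$, because $b-\varsigma^2=p-2\epsilon\sigma>0$.

## Appendix B: Bounds on the angular eigenvalue

With $z$ the cosine of the polar angle, $L$ is an eigenvalue of

$$
\mathsf L=\mathsf L_0+c^2(1-z^2)-2cnz-2cm,\qquad\mathsf L_0\equiv-\partial_z(1-z^2)\partial_z+\frac{(m-nz)^2}{1-z^2}+n^2 . \tag{B1}
$$

Let $\ell_0\equiv\max(m,n)$ and $\ell_1\equiv\min(m,n)$. The eigenvalues of $\mathsf L_0$ are $\ell(\ell+1)$, with $\ell\ge\ell_0$.

### 1. General bounds

We use Barta's method [26]. The positive function

$$
Y=(1+z)^{(m+n)/2}(1-z)^{|m-n|/2}e^{\kappa z},\qquad\kappa\equiv\frac{cn}{\ell_0+1}\le c,
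$$

satisfies $\mathsf LY/Y=\ell_0(\ell_0+1)-2cm-2\kappa\ell_1+(c^2-\kappa^2)(1-z^2)$. Pairing $\mathsf LY$ with the positive ground state gives

$$
L\ge\ell_0(\ell_0+1)-2cm-\frac{2cn\ell_1}{\ell_0+1}. \tag{B2}
$$

Together with $2c<m$, this yields Eq. (2.8).

We may also write

$$
\mathsf L=-\partial_z(1-z^2)\partial_z+\Big(\frac{m-nz}{\sqrt{1-z^2}}-c\sqrt{1-z^2}\Big)^2+n^2-4cnz .
$$

By the triangle inequality, the square root of the quadratic form of the first two terms differs by at most $c$, on normalized functions, from its value at $c=0$. The min–max principle then gives

$$
L\ge\Big(\sqrt{\ell(\ell+1)-n^2}-c\Big)^2-4cn\ge(\ell-c)^2-4\ell\qquad(\ell\ge4). \tag{B3}
$$

Applied directly to Eq. (B1), it gives

$$
-2cn\le L-\ell(\ell+1)+2cm\le c^2+2cn . \tag{B4}
$$

### 2. The case $n=m=2$

For $c=1$ we have $e^{-z}\mathsf Le^z=\mathsf L_0+(\mathsf L_0z-z\mathsf L_0)-4z-4$. In the eigenbasis of $\mathsf L_0$, the non-zero matrix elements of $z$ are given by

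$$
\langle j|z|j\rangle=\frac4{j(j+1)},\qquad\langle j-1|z|j\rangle^2=\frac{(j^2-4)^2}{j^2(4j^2-1)} .
$$

The conjugated operator is thus tridiagonal. As in [27], $L$ is an eigenvalue if

$$
L=d_2+\cfrac{g_3}{d_3-L+\cfrac{g_4}{d_4-L+\cdots}},\qquad d_j\equiv j(j+1)-4-\frac{16}{j(j+1)},\quad g_j\equiv\frac{4(j^2-4)^3}{j^2(4j^2-1)} . \tag{B5}
$$

For $-0.457\le L\le-0.456$, all the numerators and denominators are positive. The tails beginning with $g_6$, $g_5$, $g_4$ and $g_3$ then lie, in turn, in

$$
(0,\,0.67),\qquad(0.562,\,0.578),\qquad(0.4223,\,0.4229),\qquad(0.21033,\,0.21039).
$$

Since $d_2=-2/3$, the right-hand side of Eq. (B5) maps this interval continuously into $(-0.4564,-0.4562)$, and so has a fixed point there. By Eq. (B4), the eigenvalues with $\ell\ge3$ are at least $4$. The fixed point is therefore $L_*$.

The lowest eigenvalue of $\mathsf L-c^2$ is a minimum of concave functions of $c$, so it is concave. It equals $L_*-1$ at $c=1$ and, by Eq. (B2), it is at least $29/12$ at $c=1/2$. For $c=1-\tau$ with $\tau\le1/2$, this gives $L-c^2\ge L_*-1+7.7\tau$. Eq. (2.9) follows.

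## Appendix C: Elementary inequalities

Here $n=2$ and $L<7/2$, and

$$
\mathcal C_0=L^2(L-2)^2+\epsilon^2(10L^2-4L+4+9\epsilon^2).
$$

We make two preliminary remarks.

First, fix $m$, $c$, $L$ and a number $\mathcal K\ge1$. The derivative of $\mathcal K\mathcal C_0-\mathcal C$ with respect to $\epsilon^2$ is $\mathcal K(10L^2-4L+4+18\epsilon^2)-36$. This is positive in cases (i) and (iii), where $\epsilon\ge3/2$. It is also positive in case (ii), where $\mathcal K=2.4$, $L\ge1$ and $\epsilon\ge3/4$. It therefore suffices to prove $\mathcal C\le\mathcal K\mathcal C_0$ at $\epsilon=2c$, where

$$
\mathcal C-\mathcal C_0=(b-\epsilon^2)\big[10L^2-28L+16+9(b+\epsilon^2)\big]. \tag{C1}
$$

Second, if $D\ge0$ and $\delta^2\le D^2$, then

$$
Z_0\le e^{2\pi(D-\epsilon)}\Big(\frac{1+e^{-2\pi D}}{1-e^{-2\pi\epsilon}}\Big)^2 . \tag{C2}
$$

For $m=2$ we have $c=1-\tau$, and Eq. (2.7) gives

$$
2(1-\tau)\le\epsilon<2\sqrt{\frac{1-\tau}{1+\tau}},\qquad p>\frac{8\tau(1-\tau)}{1+\tau}. \tag{C3}
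$$

### 1. Case (i): $m=2$ and $\tau\le1/4$

We first show that $\mathcal C/\mathcal C_0\le1+\frac{16}3\tau$. Using Eq. (C1) and dropping $L^2(L-2)^2$ from $\mathcal C_0$, it suffices that

$$
(80c-30)L^2+(84-32c)L+288c^3-184c-48\ge0 .
$$

The left-hand side increases with $L$ for $L\ge-0.46$. By Eq. (2.9) we may put $L=-0.46+5.7\tau$, which gives the cubic

$$
42.66-677.448\,\tau+3090.42\,\tau^2-2887.2\,\tau^3 .
$$

This cubic is convex on $[0,1/4]$. At $\tau=0.135$ its value exceeds $0.42$ and its slope has modulus less than $1$, so it is positive on the whole interval.

Next, $(1+\frac{14}3\tau)(1-\tau)\ge1+\tau$. Eq. (C3) then gives $(1+\frac{14}3\tau)(1+\eta)\ge1+\frac{16}3\tau$. This proves the first inequality in Eq. (4.10).

For the second inequality, define

$$
d_*\equiv\delta_*-2,\qquad\Upsilon\equiv1.3\tau+1.7\tau^2,\qquad D\equiv\epsilon+d_*-\Upsilon .
$$

Eq. (C3) gives $2-2\tau\le\epsilon\le2-\frac74\tau$. Thus $D>1.118$ and $0\le\delta_*-D\le3.73\tau$. Furthermore,

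$$
\begin{aligned}
D^2-\delta^2&=L-L_*-(4-2\epsilon)d_*-\Upsilon(2\epsilon+2d_*-\Upsilon)\\
&\ge\tau\big[5.7-0.21-(1.3+1.7\tau)(4.11-4.8\tau)\big]\ge0.12\,\tau .
\end{aligned}
$$

Eq. (C2) and the mean value theorem now give

$$
\ln\frac{Z_0}{Z_*}\le-2\pi\Upsilon+4\pi\tau\Big(3.73\,e^{-2.236\pi}+\frac2{e^{3\pi}-1}\Big)\le-8.1\tau-10.6\tau^2 .
$$

On the other hand, $\tau^{-1}\ln[(1+\frac{14}3\tau)/(1-3.4\tau)]$ is convex, since it is the average over $[0,\tau]$ of a convex function. Its values at $\tau=0$ and $1/4$ are below $8.07$ and $10.69$, so it is at most $8.07+10.5\tau$. This completes the proof of Eq. (4.10).

### 2. Case (ii): $m=2$ and $1/4<\tau<5/8$

Here $3/8<c<3/4$ and $1<6-\frac{20}3c\le L<7/2$. Let $G\equiv12\,\mathcal C_0-5\,\mathcal C$, evaluated at $\epsilon=2c$. Then

$$
\partial_LG=28L(L-1)(L-2)+112c^2(5L-1)-160c(1-c)(5L-7).
$$

For $c\ge1/2$, this is at least $-11+28(5L-1)-40\max(5L-7,0)>0$. For $c\le1/2$ we have $L\ge8/3$, and it is at least $124(L-2)+15(5L-1)-40(5L-7)=17-L>0$.

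We may therefore put $L=6-\frac{20}3c$. With $\lambda=L-2$, we then have exactly

$$
\begin{aligned}
G={}&22(\lambda^2-0.43\lambda-1.2)^2+\lambda^2(0.8103\lambda^2+0.1152\lambda+0.201)\\
&+(9\lambda^2-35.2608\lambda+47.1168).
\end{aligned}
$$

The last two quadratics have negative discriminant. Hence $G>0$ and $\mathcal C/\mathcal C_0\le2.4$.

By Eq. (C3), $3/4<\epsilon<1.55$ and $p>1.15$. Also $\delta^2\le\epsilon^2-5/4$. If $\delta^2\le0$, then $Z_0\le\sinh^{-2}(3\pi/4)<0.04$. Otherwise $\epsilon>1.118$, and Eq. (C2) applies with $D=\epsilon-0.47$, giving $Z_0<0.06$.

### 3. Case (iii): $m\ge3$

Since $m(m+1)\tau\le L<7/2$, we have $\tau<7/24$ and $\epsilon\ge2c>17/8$. Also $\mu\ge4m\tau\ge4\epsilon\tau$. Eq. (C2) therefore applies with $D=\epsilon-2\tau$, and gives $Z_0\le1.01\,e^{-4\pi\tau}$.

At $\epsilon=2c$ we have $b-\epsilon^2=2m^2\tau(1-\tau)\le2L$ and $9\epsilon^2>40.6$. Eq. (C1) gives

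$$
\frac{\mathcal C}{\mathcal C_0}\le1+\frac{2\tau}{1-\tau}\Big[1+\frac{12-24L+9b}{10L^2-4L+4+9\epsilon^2}\Big]. \tag{C4}
$$

The square bracket is at most $1+(12+9\epsilon^2)/(3.6+9\epsilon^2)<9/4$. Thus $\mathcal C/\mathcal C_0\le(1+3.5\tau)/(1-\tau)$.

For $\tau\le1/5$ this last ratio is at most $e^{4.75\tau}$, so

$$
(1+Z_0)\frac{\mathcal C}{\mathcal C_0}\le\frac{1+3.5\tau}{1-\tau}+1.01\,e^{-7.8\tau}.
$$

The right-hand side is convex, and it is smaller than $2.34$ at both $\tau=0$ and $\tau=1/5$.

For $\tau>1/5$ we must have $m=3$, $L>2.4$ and $b\le9$. The square bracket in Eq. (C4) is then at most $1+35.4/92.6<1.39$, and its prefactor is below $14/17$. Hence $\mathcal C/\mathcal C_0<2.15$. Since $Z_0<0.082$, the product is again smaller than $2.34$.
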